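\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\la}{\lessapprox}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Critical drift regularity and local times for stochastic differential equations driven by fractional Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how singular the drift of a one-dimensional equation driven by a fractional Brownian motion may be. For every Hurst parameter $H\neq1/2$, the equation is well posed in law for drifts of H\"older--Besov regularity $\alpha$ if and only if $\alpha>\max\{-\frac1{2H},\frac23-\frac2{3H}\}$. The same is true for gradient drifts in any dimension $d$. When $dH<1$, all these solutions have jointly continuous local times, whose H\"older exponent in time is $1-dH$.
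\end{abstract}

\section{Introduction}

This paper is concerned with the stochastic differential equation (SDE)
\begin{equation}\label{sde}
X_t=x+\int_0^tb(X_s)\,ds+B_t,\qquad t\in[0,1].
\end{equation}
Here $B$ is a fractional Brownian motion in $\R^d$ with Hurst parameter $H\in(0,1)$, and $b$ is a distribution in the H\"older--Besov space $\cC^\alpha=B^\alpha_{\infty,\infty}(\R^d;\R^d)$. We assume that $b$ is a gradient, that is, $\partial_pb^q=\partial_qb^p$, and we write $\cG^\alpha$ for the set of such drifts. When $d=1$ this is no restriction.

For equations with smooth elliptic coefficients, Lou and Ouyang \cite{LO} proved that the local time $L(t,y)$ exists when $dH<1$. They also found its H\"older exponent in time when $d=1$ and $1/4<H<1/2$. Sottinen, S\"onmez and Viitasaari \cite{SSV} extended the regularity results to $dH<1$, and Butkovsky, L\^e and Mytnik \cite{BLM} treated measure drifts when $(d+1)H<1$. For a singular $b$ the drift term is formally the pairing of $b$ with $L(t,\cdot)$. The basic question is how singular $b$ can be before this pairing, and with it the equation, loses its meaning.

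Catellier and Gubinelli \cite{CG} proved strong well-posedness for $\alpha>1-\frac1{2H}$. Weak solutions exist for
\begin{equation}\label{young}
\alpha>\frac12-\frac1{2H},
\end{equation}
see \cite{ART,GG}. For $H\le1/2$, Butkovsky and Mytnik \cite{BM} proved that in this range they are unique in law in a natural class, and are the limits of all smooth approximations. Recent work treats integrable drifts \cite{BLMa} and, for $H>1/2$, the sign drift and bounded drifts \cite{SM,WA}. We know of no result for general drifts below \eqref{young} when $H\ne1/2$, even on the line. More is known for Markovian noise. On the line, Brownian motion admits every $\alpha>-1$ by means of the scale function \cite{FRW}. For Brownian and stable noises, rough path and paracontrolled methods solve the Kolmogorov equation below the analogue of \eqref{young}, provided $b$ comes with additional second order data \cite{DD,CC,KP}. Neither a scale function nor such a Kolmogorov equation is available for \eqref{sde}.

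Call a drift smooth if it is bounded together with all its derivatives. We say that \eqref{sde} is \emph{well posed in $\cG^\alpha$} if the following holds. Whenever smooth drifts $b^{(k)}\in\cG^\alpha$ are bounded in $\cC^\alpha$ and converge to $b$ as distributions, the laws of the corresponding pairs $(X^{(k)},B)$ on $C([0,1];\R^{2d})$ converge weakly to a limit that depends only on $b$ and $x$. Set
\[
\alpha_H=\begin{cases}-\dfrac1{2H},&H\le1/4,\\[2mm] \dfrac23-\dfrac2{3H},&H\ge1/4.\end{cases}
\]
Let $S_nb$ denote the symmetric Littlewood--Paley approximations of $b$, defined in Section 2. As in \cite{LO}, the pathwise H\"older exponent of a local time is
\[
\mathfrak h(t)=\sup\Big\{p>0:\ \lim_{\varepsilon\downarrow0}\ \sup_y\frac{L(t+\varepsilon,y)-L(t,y)}{\varepsilon^p}=0\Big\}.
\]
Our main result is the following.

\begin{theorem}\label{main}
Let $d\ge1$ and $H\in(0,1)$.
\begin{itemize}
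\item[(1)] If $\alpha>\alpha_H$, then \eqref{sde} is well posed in $\cG^\alpha$. The limit is a weak solution: almost surely, uniformly in $t$,
\begin{equation}\label{limiteq}
X_t=x+\lim_{n\to\infty}\int_0^tS_nb(X_s)\,ds+B_t .
\end{equation}
\item[(2)] If $H\ne1/2$ and $\alpha\le\alpha_H$, then \eqref{sde} is not well posed in $\cG^\alpha$.
\item[(3)] If $\alpha>\alpha_H$ and $dH<1$, then $X$ has a local time that is jointly continuous on $[0,1]\times\R^d$. It is H\"older continuous in $t$ of every order below $1-dH$, uniformly in $y$, and almost surely $\mathfrak h(t)=1-dH$ for all $t\in[0,1)$.
\end{itemize}
\end{theorem}

No additional data on $b$ are needed in (1). The limit is also the unique solution in law of \eqref{limiteq} in an explicit class (Theorem \ref{compare}). We make no claim about strong solutions. For $H=1/4$ the theorem lowers the threshold from $-3/2$ to the optimal value $-2$. A periodic white noise drift on the line is covered for $H<4/7$, while \eqref{young} requires $H<1/2$. Since Brownian motion admits every $\alpha>-1$ and $\alpha_H\to-2/3$ as $H\to1/2$, the critical exponent on the line is discontinuous at $H=1/2$.

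When $d=1$ and $H>1/4$, the change of variable $y\mapsto\int_0^ydz/V_1(z)$ reduces the equation $dX=V_0(X)dt+V_1(X)dB$ of \cite{LO} to \eqref{sde}. So the same threshold and the same local time statement hold there, for $V_0\in\cC^\alpha$ and smooth elliptic $V_1$.

Here is where $\alpha_H$ comes from. Suppose $b$ oscillates with wavelength $\delta$ and amplitude $\delta^\alpha$. The noise crosses one wavelength in time $\delta^{1/H}$. In that time the drift moves the particle by $\delta^a$ wavelengths, where $a=\alpha+1/H-1$. Expanding in $\delta^a$ produces velocities of orders $\delta^\alpha$, $\delta^{\alpha+a}$ and $\delta^{\alpha+2a}$. The first is centered, and its time integral has size $\delta^{\alpha+1/(2H)}$. The second is small precisely under \eqref{young}, but for a gradient it averages out. The third has a nonzero mean unless $H=1/2$. This is a form of the ratchet effect, known in physics for correlated noise \cite{Ma}. The first and third terms give the two branches of $\alpha_H$.

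The proof uses the idea of freezing the drift over a short time, from \cite{FP,DR}, and a form of L\^e's stochastic sewing argument \cite{Le}. The expansions are in the spirit of paracontrolled calculus \cite{GIP}.

Section 2 contains the basic tools, the averaging of the second order term and an a priori estimate. Parts (1), (2) and (3) of Theorem \ref{main} are proved in Sections 3, 4 and 5.

\section{SDEs with smooth drift}

We use the representation
\[
B_t=c_H\int_\R\big((t-r)_+^{H-1/2}-(-r)_+^{H-1/2}\big)\,dW_r,\qquad t\in\R,
\]
normalized so that $B_1$ is standard Gaussian. The filtration $(\F_t)$ is such that the increments of the Wiener process $W$ before $t$ are $\F_t$-measurable, and those after $t$ are independent of $\F_t$. A weak solution is one adapted to such a filtration. We write $\E_s=\E(\cdot|\F_s)$, $f_{s,t}=f_t-f_s$, and $\|\cdot\|_m$ for the norm of $L^m(\Omega)$, $m\ge2$. The representation gives
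\begin{equation}\label{pred}
\|\E_{v-h}B_{v-r,v}\|_m\le C_m\,r\,h^{H-1},\qquad 0\le r\le h/2 .
\end{equation}

\subsection{Littlewood--Paley blocks and conditional expectations}

Fix a real even Schwartz function $K$ whose Fourier transform equals $1$ on $\{|k|\le1\}$ and vanishes on $\{|k|\ge2\}$. Let $S_j$ be convolution with $2^{jd}K(2^j\cdot)$. Put $\Delta_0=S_0$, $\Delta_j=S_j-S_{j-1}$ and $b_j=\Delta_jb$, so that $\|b\|_{\cC^\alpha}=\sup_j2^{j\alpha}\|b_j\|_\infty$. To the index $j$ we attach a length and a time,
\[
\delta=\delta_j=2^{-j},\qquad\tau=\tau_j=\big((j+1)2^{-j}\big)^{1/H}.
\]
The times $\tau_j\le1$ are nonincreasing, and $\tau_{j+3}\le\tau_j/2$.

We write $A\lesssim A'$ for $A\le CA'$, and $A\la A'$ for $A\le C(1+j)^CA'$. Constants may depend on $d$, the exponents and $m$. Unless stated otherwise, they depend on $b$ only through a bound on $\|b\|_{\cC^\alpha}$. The symbol $O(A)$ stands for a random variable whose $L^m$ norm is $\la A$ for every $m$. A quantity bounded by $Ce^{-cj^2}$ is called \emph{negligible}. For $\alpha<0$ we use without comment the bound
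\[
\|\nabla^kb_j\|_\infty+\|\nabla^kS_jb\|_\infty\lesssim\delta^{\alpha-k}.
\]

The first lemma plays the role of local nondeterminism. It allows the test function to depend on the future of the noise.

\begin{lemma}\label{smooth}
Let $0\le s<t$ and let $\zeta$ be $\F_s$-measurable. Let $G$ be a bounded random function on $\R^d$, measurable with respect to $\F_s\vee\sigma(B_{t,v}:v\ge t)$, with spectrum in $\{c_12^j\le|k|\le c_22^j\}$, where $c_1>0$. Then
\[
|\E_sG(\zeta+B_{s,t})|\le C\exp\{-c4^j(t-s)^{2H}\}\,\E_s\|G\|_\infty .
\]
The exponential factor is negligible when $t-s\ge\tau_j/2$.
\end{lemma}

\begin{proof}
Take a smooth $\chi$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. Put $g(r)=c\int_0^r(r-w)^{1/2-H}\chi''(w)dw$. For a suitable $c$, the composition rule for fractional integrals gives $c_H\int_0^v(v-r)^{H-1/2}g(r)dr=\chi(v)$. Integration by parts shows that $|g(r)|\lesssim r^{-1/2-H}$ for $r\ge2$, so $g\in L^2(0,\infty)$.

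Let $h=t-s$, and let $\xi$ be $\int_s^\infty g((r-s)/h)dW_r$, normalized to be standard Gaussian. Computing covariances, we find
\[
B_{s,v}=B'_v+c'h^H\chi((v-s)/h)\,\xi,\qquad v\ge s,
\]
where $c'>0$ and $\xi$ is independent of $\F_s\vee\sigma(B')$. The increments of $B$ after $t$ are those of $B'$. Integrating out $\xi$ therefore replaces $G$ by its convolution with a Gaussian density of variance $c'^2h^{2H}$. For functions with spectrum in the given annulus, this convolution multiplies the supremum norm by at most $Ce^{-c4^jh^{2H}}$ \cite[Lemma 2.4]{BCD}.
\end{proof}

\begin{lemma}\label{sew}
Let $\Gamma$ be adapted on $[s,t]\subset[0,1]$, with $\sup_v\|\Gamma_v\|_m<\infty$. The hypotheses below are for all $s\le r<v\le t$.
\begin{itemize}
\item[(i)] If $\|\E_r\Gamma_v\|_m\le A(v-r)^{-\vartheta}$ with $0\le\vartheta<1/2$, then $\|\int_s^t\Gamma\|_m\lesssim A(t-s)^{1-\vartheta}$.
\item[(ii)] Let $Y$ be adapted, with $\sup_v\|Y_v\|_2\lesssim1$ and $\|\E_rY_{r,v}\|_2\lesssim(v-r)^{\varrho}$. If $\|\int_r^v\Gamma\|_2\le A(v-r)^{1-\vartheta}$ with $0\le\vartheta<\varrho\le1$, then $|\E\int_s^tY\cdot\Gamma|\lesssim A$.
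\end{itemize}
\end{lemma}

\begin{proof}
Divide $[s,t]$ into $2^k$ equal intervals. Let $v_k$ and $v^k$ be the left and right ends of the interval containing $v$.

(i) The integrals of $\E_{v_{k+1}}\Gamma_v-\E_{v_k}\Gamma_v$ over these intervals are martingale differences. By Burkholder's inequality their sum has norm $\lesssim2^{k/2}A(2^{-k}(t-s))^{1-\vartheta}$, which is summable in $k$. The same inequality gives $\int_s^t(\Gamma_v-\E_{v_k}\Gamma_v)dv\to0$. The remaining term $\int_s^t\E_s\Gamma_vdv$ is bounded directly.

(ii) Let $I_k=\E\int_s^tY_{v^k}\cdot\Gamma_vdv$. Then $|I_0|\lesssim A$, and conditioning on $\F_v$ shows that $I_k\to\E\int_s^t Y\cdot\Gamma$. Conditioning at the midpoints of the intervals gives $|I_{k+1}-I_k|\lesssim A2^{-k(\varrho-\vartheta)}$.
\end{proof}

To evaluate a random field $g$ at random points we use the norm
\[
\tn{g}_m=\sup_z\Big\|\sup_y\frac{|g(y)|}{1+|y-z|}\Big\|_m .
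\]
Thus $\|g(\zeta)\|_m\le\tn{g}_{2m}(1+\|\zeta-z\|_{2m})$ for any random $\zeta$ and fixed $z$. For $m>d$ we have
\begin{equation}\label{sob}
\tn{\nabla^kS_jg}_m\lesssim2^{j(k+d/m)}\sup_y\|g(y)\|_m .
\end{equation}
Indeed, by H\"older's inequality,
\[
|\nabla^kS_jg(y)|\lesssim2^{j(k+d/m)}(1+|y-z|)\Big(\int\frac{|g(w)|^m}{(1+|w-z|)^m}dw\Big)^{1/m}.
\]
We often apply \eqref{sob} to $\Delta_jg=S_{j+1}\Delta_jg$.

\subsection{The second order term}

Part (1) of Theorem \ref{main} becomes stronger as $\alpha$ decreases. So until the end of Section 3 we assume $\alpha_H<\alpha<\frac12-\frac1{2H}$ and $b\in\cG^\alpha$. Put $a_*=\alpha+1/H-1$ and $\beta_*=H(1+a_*)=1+\alpha H$. Our assumptions give
\[
0<a_*<-\alpha,\qquad\alpha+a_*+\min(a_*,1)>0,\qquad\beta_*>1/2 .
\]
Fix $0<a<a_*$ and $0<\gamma<\min(a,1)$ such that
\[
3\kappa:=\alpha+a+\gamma>0,\qquad\beta:=H(1+a)>1/2 .
\]
The number $a$ may be taken arbitrarily close to $a_*$. Let $\theta=H\gamma$ and fix $\theta'\in(\theta,Ha)$. Then
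\begin{equation}\label{expo}
\begin{gathered}
\theta<\min(H,1-H),\qquad1-\theta'>\beta_*,\\
\tau\delta^{\alpha-1}\lesssim\delta^a,\qquad\tau^\beta\la\delta^{1+a},\qquad\tau\lesssim\delta^{a+\gamma}.
\end{gathered}
\end{equation}

Let $\psi$ be any continuous adapted process with $\psi_t=0$ for $t\le0$. Define
\begin{gather*}
X_v=x+B_v+\psi_v,\qquad X^j_v=x+B_v+\psi_{v-\tau_j},\\
N^j_t=\int_0^tb_j(X^j_v)\,dv,\qquad R^j_t=\int_0^t\big(b_j(X_v)-b_j(X_v^j)\big)\,dv .
\end{gather*}
By Lemma \ref{smooth}, $\E_{v-h}b_j(X^j_v)$ is negligible for $\tau\le h\le v$. Hence it is $\lesssim\delta^\alpha(\tau/h)^\vartheta$ for all $0<h\le v\le1$ and any fixed $\vartheta\ge0$. For $\beta_1\in(1/2,\beta_*)$, Lemma \ref{sew}(i) now gives $\varepsilon>0$ such that, whatever $\psi$ is,
\begin{equation}\label{N}
\|N^j_{s,t}\|_m\lesssim\delta^\alpha\tau^{1-\beta_1}(t-s)^{\beta_1}\lesssim2^{-\varepsilon j}(t-s)^{\beta_1}.
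\end{equation}

The next lemma is the essential use of the gradient assumption.

\begin{lemma}\label{res}
Let $\ell\in(0,1]$, and suppose that $\|\psi_{s,t}\|_m\le C_m(t-s)^\beta$ for all $m$ whenever $t-s\le\ell$. Let $(P,P')$ be either $(\Delta_j,S_{j+2})$ or $(S_n,\Delta_j)$ with $n\le j$. For $r\in[0,\tau]$ put
\[
\Theta^r_v=\nabla Pb(X_v)\,P'b(X_v-B_{v-r,v}).
\]
Then, uniformly in $\ell$, $n$ and $r$,
\[
\|\E_{v-h}\Theta_v^r\|_m\la\delta^{2\alpha-1}(\tau/h)^\theta,\qquad0<h\le\min(v,\ell).
\]
\end{lemma}

\begin{proof}
Write $F(z,w)=\nabla Pb(z)P'b(z-w)$ and $Z=B_{v-r,v}$. We have $|F|\lesssim\delta^{2\alpha-1}$ and $|\nabla F|\lesssim\delta^{2\alpha-2}$. In particular we may assume $h\ge2\tau$.

\medskip\noindent{\it Step 1.} Let $\bar F(z)=\E F(z,Z)$. We claim that for every Schwartz function $\phi$,
\begin{equation}\label{div}
\|\phi*\bar F\|_\infty\la\delta^{2\alpha}\|\nabla\phi\|_{L^1}.
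\end{equation}
Since $\partial_qb^p=\partial_pb^q$, the $p$th component of $\bar F$ is $\sum_q(K_1*g^q)(K_2*g^q)$, where $g=S_{j+3}b$. Here $K_1$ is the kernel of $P'$ convolved with the law of $Z$, and $K_2$ is the kernel of $\partial_pP$. The first is even and the second is odd. With $\Pi_{y,y'}(z)=g(z-y)\cdot g(z-y')$, the substitution $(y,y')\mapsto(-y,-y')$ gives
\[
\bar F^p(z)=\frac12\iint K_1(y)K_2(y')\big[\Pi_{y,y'}(z)-\Pi_{y,y'}(z+y+y')\big]\,dy\,dy' .
\]
Now \eqref{div} follows, because $|\Pi_{y,y'}|\lesssim\delta^{2\alpha}$ and
\[
\iint|K_1(y)K_2(y')|\,|y+y'|\,dy\,dy'\lesssim1+\tau^H/\delta\la1 .
\]

\medskip\noindent{\it Step 2.} Let $\Gamma_h(y)=\E_{v-h}F(y+B_v,Z)$. We show that
\begin{equation}\label{Gam}
\big\|\,\|\Gamma_h\|_\infty+h^H\|\nabla\Gamma_h\|_\infty\big\|_m\la\delta^{2\alpha-1}(\tau/h)^{\min(H,1-H)}.
\end{equation}
Put $\mu=\E_{v-h}Z$ and $U=B_v-\E_{v-h}B_v$. The components of $U$, $U-(Z-\mu)$ and $Z-\mu$ have variances $ch^{2H}$, $c(h-r)^{2H}$ and at most $r^{2H}$. By polarization and Gaussian regression,
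\[
Z=\mu+\lambda U+Z',\qquad|\lambda|\lesssim r/h+(r/h)^{2H},
\]
with $Z'$ independent of $\F_{v-h}\vee\sigma(U)$. Let $D(z,w)=\E F(z,w+Z')-\bar F(z)$. Then
\[
|D(z,w)|\lesssim\delta^{2\alpha-2}(|w|+\E|\mu+\lambda U|),\qquad|\nabla_wD|\lesssim\delta^{2\alpha-2}.
\]
If $\phi$ is the density of $U$ and $y'=y+\E_{v-h}B_v$, then
\[
\Gamma_h(y)=\int\big[\bar F(z)+D(z,\mu+\lambda(z-y'))\big]\,\phi(z-y')\,dz .
\]
Differentiating in $y$ and using \eqref{div}, we get
\[
\|\Gamma_h\|_\infty+h^H\|\nabla\Gamma_h\|_\infty\la\delta^{2\alpha}h^{-H}+\delta^{2\alpha-2}\big(|\mu|+\E|\mu|+|\lambda|h^H\big).
\]
This implies \eqref{Gam}, by \eqref{pred} and $\delta\le\tau^H\la\delta$.

\medskip\noindent{\it Step 3.} Let $h_k=2^{-k}h$ for $0\le k\le k_0$, where $h_{k_0}\in[2\tau,4\tau)$. Put $y_k=x+\psi_{v-h_k}$. Replacing $X_v$ by $y_{k_0}+B_v$ changes $\Theta_v^r$ by $O(\delta^{2\alpha-1+a})$, and $\delta^a\le\tau^\theta$. Moreover,
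\[
\E_{v-h}F(y_{k_0}+B_v,Z)=\Gamma_h(y_0)+\sum_{k=1}^{k_0}\E_{v-h}\big[\Gamma_{h_k}(y_k)-\Gamma_{h_k}(y_{k-1})\big].
\]
By \eqref{Gam}, the first term satisfies the required bound. The $k$th term of the sum has norm
\[
\la\delta^{2\alpha-1}(\tau/h_k)^\theta h_k^{\beta-H}\le\delta^{2\alpha-1}\tau^\theta .
\]
Since $k_0\lesssim1+j$ and $h\le1$, the lemma follows.
\end{proof}

\subsection{A priori estimate}

We call a weak solution $X=x+B+\psi$ of \eqref{limiteq} \emph{controlled} if, for all $m$ and all $\beta_1<\beta_*$, there is a constant $C$ such that
\begin{equation}\label{ctrl}
\|\psi_{s,t}\|_m\le C(t-s)^{\beta_1},\qquad\|R^j_{s,t}\|_m\le C2^{-\kappa j}(t-s)^{1-\theta'}
\end{equation}
for all $j$ and $0\le s<t\le1$.

\begin{proposition}\label{apriori}
If $b\in\cG^\alpha$ is smooth, the solution of \eqref{sde} is controlled. The constants do not depend on $x$, and depend on $b$ only through a bound on $\|b\|_{\cC^\alpha}$.
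\end{proposition}

\begin{proof}
Since $b$ is smooth, $\psi=\sum_j(N^j+R^j)$. Given $\ell\in(0,1]$ and a stopping time $\sigma\le1$, write
\[
[f]_p=\sup\{|f_{s,t}|/(t-s)^p:\ 0\le s<t\le\sigma,\ t-s\le\ell\}.
\]
Kolmogorov's chaining argument bounds these seminorms using only increments of length at most $\ell$, with constants independent of $\ell$.

\medskip\noindent{\it Step 1.} Suppose that all moments of $[\psi]_\beta$ are bounded by given constants. We prove that
\begin{equation}\label{Rsum}
\sum_{i\ge j}[R^i]_{1-\theta'}\le\Xi\,2^{-\kappa j}\qquad\text{whenever }\tau_j\le\ell .
\end{equation}
Here and below, $\Xi$ denotes a random variable whose moments are bounded in terms of those constants and $\|b\|_{\cC^\alpha}$. We build all processes from $\psi_{\cdot\wedge\sigma}$. This does not change them up to time $\sigma$, and it makes Lemma \ref{res} applicable.

Let $\tau\le\ell$ and $\tau\le v\le\sigma$. The equation gives
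\[
\psi_{v-\tau,v}=\int_0^\tau S_{j+2}b(X_{v-r})\,dr+\sum_{i\ge j+3}(N^i+R^i)_{v-\tau,v}.
\]
Insert this in the first order Taylor expansion of $b_j(X_v)-b_j(X^j_v)$. Since $X_{v-r}=X_v-B_{v-r,v}-\psi_{v-r,v}$, we obtain
\begin{equation}\label{Rexp}
\frac{d}{dv}R^j_v=Q^j_v+\nabla b_j(X_v^j)\sum_{i\ge j+3}R^i_{v-\tau,v}+E^j_v .
\end{equation}
Here $|E^j_v|\la(1+[\psi]_\beta)^2\delta^{\alpha+2a}$ by \eqref{expo}, and, with $(P,P')=(\Delta_j,S_{j+2})$,
\[
Q^j_v=\int_0^\tau\Theta^r_v\,dr+C^j_v,\qquad C_v^j=\nabla b_j(X^j_v)\sum_{i\ge j+3}N^i_{v-\tau,v}.
\]
We use this definition of $Q^j_v$ for all $v\in[\tau,1]$, and put $Q^j_v=0$ for $v<\tau$.

By \eqref{N}, $C^j_v=O(\delta^{\alpha+a})$. We claim that $\E_{v-\tau}C_v^j$ is negligible. Consider $\nabla b_j(X^j_v)b_i(X^i_w)$ for $w\in[v-\tau,v]$ and $i\ge j+3$. If $w-\tau_i\ge v-\tau$, apply Lemma \ref{smooth} on $[w-\tau_i,w]$ to
\[
G(y)=\nabla b_j(y+B_{w,v}+\psi_{v-\tau})\,b_i(y+\psi_{w-\tau_i}).
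\]
Its spectrum lies in $\{2^{i-2}\le|k|\le2^{i+2}\}$, so the conditional expectation is $\lesssim e^{-ci^2}$. The other values of $w$ form an interval of length $\tau_i$, on which $v-w\ge\tau/2$. For these, $\E_w\nabla b_j(X_v^j)$ is negligible. The claim follows, because $\sum_i\tau_i\delta_i^\alpha<\infty$.

Together with Lemma \ref{res}, this gives $\|\E_{v-h}Q^j_v\|_m\la\delta^{\alpha+a}(\tau/h)^\theta$ for $h\le\min(v,\ell)$. By Lemma \ref{sew}(i),
\[
\Big\|\int_s^tQ^j_v\,dv\Big\|_m\la\delta^{3\kappa}(t-s)^{1-\theta},\qquad t-s\le\ell .
\]
Chaining and summation over $j$ give $[\int_0^\cdot Q^j]_{1-\theta'}\le\Xi2^{-\kappa j}$. For $v<\tau$ we only use $|\frac d{dv}R^j_v|\la[\psi]_\beta\delta^{\alpha+a}$, together with $\min(\tau,t-s)\le\tau^\theta(t-s)^{1-\theta}$.

Let $T_j$ be the left side of \eqref{Rsum}. Integrating \eqref{Rexp}, we find
\[
T_j\le T_{j+1}+\Xi2^{-\kappa j}+C\delta^{\alpha-1}\tau^{1-\theta'}T_{j+3}\le\big(1+C\delta^{a-\theta'/H}\big)T_{j+1}+\Xi2^{-\kappa j}.
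\]
The product of these factors converges, since $\theta'<Ha$. Also $T_j\to0$, since $b$ is smooth. Iterating proves \eqref{Rsum}.

\medskip\noindent{\it Step 2.} Fix $\ell$. As $\psi$ is Lipschitz, $[\psi]_\beta$ is a continuous function of the upper time limit. Let $\sigma$ be the first time at which it reaches $1$, with $\sigma=1$ if it does not. Step 1 applies, uniformly in $\ell$.

Take $\beta_1\in(\beta,\beta_*)$. If $\tau_j>\ell\ge t-s$, then
\[
\Big|\int_s^tb_j(X_v)dv\Big|\lesssim\delta^\alpha\tau^{1-\beta_1}(t-s)^{\beta_1},
\]
which is summable in $j$. For the other $j$, use \eqref{N} with a slightly larger exponent, chaining, and \eqref{Rsum}. We obtain $[\psi]_{\beta_1}\le\Xi$, and hence $[\psi]_\beta\le\Xi\ell^{\beta_1-\beta}$. Consequently
\[
\mathbb P(\sigma<1)\lesssim\ell^{m(\beta_1-\beta)}\qquad\text{for every }m .
\]
On $\{\sigma=1\}$, the ordinary $\beta$-H\"older seminorm of $\psi$ on $[0,1]$ is at most $2/\ell$. Since $\ell$ is arbitrary, this seminorm has bounded moments of all orders.

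Any $a$ sufficiently close to $a_*$ could have been used, so the first bound in \eqref{ctrl} holds. The second follows from Step 1 with $\ell=\sigma=1$.
\end{proof}

\section{Existence and uniqueness of the solution}

We compare a controlled solution with the solution for the drift $S_nb$. Let $\Phi_{s,t}$ be the flow of \eqref{sde} with this drift. Fix a real smooth function $f$ on $[0,1]\times\R^d$, bounded with all its derivatives, and extend it by zero for $t>1$. Constants may now depend on $f$, but not on $n$. Define
\[
U_s(y)=\exp\Big\{\mathrm i\int_s^\infty f(v,\Phi_{s,v}(y))\,dv\Big\},\qquad u_s(y)=\E_sU_s(y),
\]
and
\[
\bar u_{s,t}(y)=\E_su_t(y+B_{s,t})=\E_sU_t(y+B_{s,t}).
\]
We use regular conditional distributions, so these fields are smooth in $y$. Their derivatives have deterministic bounds that depend on $n$. The flow property reads
\begin{equation}\label{flow}
u_s(y)=\E_s\big[\mathcal E(y)\,u_t(\Phi_{s,t}(y))\big],\qquad\mathcal E(y)=\exp\Big\{\mathrm i\int_s^tf(v,\Phi_{s,v}(y))dv\Big\}.
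\end{equation}
Since $|U_t|=1$ and $U_t$ depends only on the increments of $B$ after $t$, Lemma \ref{smooth} gives
\begin{equation}\label{ubar}
\|\Delta_j\bar u_{s,t}\|_\infty\lesssim\exp\{-c4^j(t-s)^{2H}\},\qquad t-s\le1 .
\end{equation}

\begin{proposition}\label{schauder}
For all $m$, $\beta_1<\beta_*$, $k\in\{1,2\}$ and $0\le t-s\le1$,
\begin{gather}
\sup_y\|u_s(y)-\bar u_{s,t}(y)\|_m\lesssim(t-s)^{\beta_1},\qquad\tn{\nabla^k\Delta_ju_s}_m\lesssim\delta^{1+a-k},\label{u1}\\
\tn{\nabla u_s}_m\lesssim1,\qquad\tn{\nabla^2u_s}_m\lesssim2^{n(1-\gamma)}.\label{u2}
\end{gather}
Moreover, let $j\ge n$ and $t=s+\tau_j$, and let $\zeta$ be $\F_s$-measurable with $\|\zeta-x\|_m\lesssim1$ for all $m$. Then
\begin{equation}\label{u3}
\nabla u_s(\zeta)=\nabla\bar u_{s,t}(\zeta)+\int_0^\tau\E_s\big[\nabla S_nb(\zeta+B_{s,s+r})\nabla u_t(\zeta+B_{s,t})\big]dr+O(\delta^{a+\gamma}).
\end{equation}
\end{proposition}

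\begin{proof}
It suffices to treat large $m$. Choose $m$ and $\lambda<1$ such that $d/m<a-\gamma$ and $\lambda(1+a)>1+d/m$. Put $\Psi=\Phi_{s,t}(y)-y-B_{s,t}$. By Proposition \ref{apriori} and stationarity of increments, all moments of $\Psi/(t-s)^{\beta_1}$ are bounded, uniformly in $n$, $s$ and $y$.

\medskip\noindent{\it Step 1.} Let $M_1=\sup_s\tn{\nabla u_s}_m$, which is finite. By \eqref{flow},
\begin{equation}\label{diff}
|u_s(y)-\bar u_{s,t}(y)|\lesssim(t-s)+\E_s\big|u_t(y+B_{s,t}+\Psi)-u_t(y+B_{s,t})\big| .
\end{equation}
The last difference is at most $2$, so it is at most twice its $\lambda$th power. By the mean value theorem and H\"older's inequality, its $L^m$ norm is $\lesssim M_1^\lambda(t-s)^{\lambda\beta}$. To estimate $\Delta_ju_s$, take $t=s+\tau_j$ and use \eqref{ubar}. Summing over $j$ with \eqref{sob}, we get
\[
M_1\lesssim\sum_j2^{j(1+d/m)}\big(e^{-cj^2}+\tau_j+M_1^\lambda\tau_j^{\lambda\beta}\big)\lesssim1+M_1^\lambda .
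\]
Thus $M_1\lesssim1$, for every $m$. Returning to \eqref{diff} gives the first bound in \eqref{u1}. The second follows from it, \eqref{ubar} and \eqref{sob}, on taking $\beta_1>\beta$ and $m$ large.

\medskip\noindent{\it Step 2.} Let $j\ge n$, $t=s+\tau_j$ and $\eta_j=\tau_j2^{n(1-\alpha)}$. Then $\eta_j\lesssim\delta^a$ and $2^{-n}\eta_j\lesssim\delta^{1+a}$. The ordinary differential equations for $\Psi$ and $J=\nabla\Phi_{s,t}(y)$ give the deterministic bounds
\begin{equation}\label{ode}
\begin{gathered}
|\Psi|\lesssim2^{-n}\eta_j,\qquad|J-I|\lesssim\eta_j,\qquad|\mathcal E-1|+|\nabla\mathcal E|\lesssim\tau,\\
\Big|J-I-\int_0^\tau\nabla S_nb(y+B_{s,s+r})\,dr\Big|\lesssim\eta_j^2 .
\end{gathered}
\end{equation}
Differentiating \eqref{flow}, we have
\begin{equation}\label{dflow}
\nabla u_s(y)=\E_s\big[\mathcal E\,J^{\mathsf T}\nabla u_t(y+B_{s,t}+\Psi)+u_t(\Phi_{s,t}(y))\nabla\mathcal E\big].
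\end{equation}
Let $M_2=\sup_s\tn{\nabla^2u_s}_m<\infty$. Bound the increment of $\nabla u_t$ by the $\lambda$th power of its mean value estimate times the $(1-\lambda)$th power of its trivial estimate. By Step 1 and H\"older's inequality,
\[
\|\nabla u_s(y)-\nabla\bar u_{s,t}(y)\|_m\lesssim\eta_j+(M_22^{-n}\eta_j)^\lambda .
\]
Use this with \eqref{ubar} and \eqref{sob} for the blocks $j>n$, and use \eqref{u1} for $j\le n$. Then
\[
M_2\lesssim2^{n(1-\gamma)}+\sum_{j>n}2^{j(1+d/m)}\big(e^{-cj^2}+\eta_j+(M_22^{-n}\eta_j)^\lambda\big)\lesssim2^{n(1-\gamma)}+M_2^\lambda .
\]
This proves \eqref{u2}.

Finally, \eqref{u2} shows that removing $\Psi$ from \eqref{dflow}, at $y=\zeta$, costs $O(\delta^{\gamma-1}\delta^{1+a})$. Hence \eqref{u3} follows from \eqref{ode}, \eqref{expo} and the symmetry of $\nabla S_nb$.
\end{proof}

\begin{theorem}\label{compare}
Let $b\in\cG^\alpha$ and let $X$ be a controlled solution. Then
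\begin{equation}\label{rate}
\Big|\E\exp\Big\{\mathrm i\int_0^1f(v,X_v)dv\Big\}-\E U_0(x)\Big|\le C2^{-\kappa n},
\end{equation}
where $C$ depends on $b$ and $X$ only through a bound on $\|b\|_{\cC^\alpha}$ and the constants in \eqref{ctrl}. In particular, all controlled solutions have the same joint law with $B$.
\end{theorem}

\begin{proof}
Put $e_s=\exp\{\mathrm i\int_0^sf(v,X_v)dv\}$ and $Y_s=e_s\nabla u_s(X_s)$.

\medskip\noindent{\it Step 1.} The function $\tilde U_s(y)=U_s(x+B_s+y)$ solves, path by path,
\[
\partial_s\tilde U+S_nb(x+B_s+y)\cdot\nabla\tilde U+\mathrm if(s,x+B_s+y)\tilde U=0 .
\]
Its gradient is bounded and Lipschitz in $(s,y)$, with deterministic constants depending on $n$. Since $\beta>1/2$, the chain rule for Young integrals gives
\[
e_1-U_0(x)=\int_0^1e_s\nabla U_s(X_s)\cdot\big(d\psi_s-S_nb(X_s)ds\big).
\]
By \eqref{N} and \eqref{ctrl}, the series $\sum_j(N^j+R^j)$ converges to $\psi$ in $L^m(\Omega;C^\beta)$. We may therefore integrate term by term and then condition on $\F_s$:
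\begin{equation}\label{duh}
\E e_1-\E U_0(x)=\sum_{j>n}\Big(\E\int_0^1Y_s\cdot dR^j_s+\E\int_0^1Y_s\cdot b_j(X^j_s)\,ds\Big).
\end{equation}

\medskip\noindent{\it Step 2.} By \eqref{u2}, $\|Y_s\|_m\lesssim1$. We claim that
\begin{equation}\label{Y}
\|\E_sY_{s,t}\|_2\lesssim(t-s)^{Ha}.
\end{equation}
The factor $e$ is adapted, bounded and Lipschitz, so it can be ignored. Choose $k$ with $2^{-k}$ comparable to $(t-s)^H$. By \eqref{u1}, replacing $u$ by $S_ku$ at both times costs at most $C2^{-ka}$. Replacing next $X_t$ by $X_s+B_{s,t}$ costs at most $C2^k(t-s)^\beta$. What remains is $\nabla S_k(\bar u_{s,t}-u_s)(X_s)$. By \eqref{sob} and \eqref{u1}, its norm is $\lesssim2^{k(1+d/m)}(t-s)^{\beta_1}$. Taking $\beta_1>\beta$ and $m$ large proves \eqref{Y}.

Since $\theta'<Ha$, Lemma \ref{sew}(ii) and \eqref{ctrl} bound the first term in \eqref{duh} by $C2^{-\kappa j}$.

\medskip\noindent{\it Step 3.} For the second term we may assume $j\ge3$. The times $s\notin[\tau,1-\tau]$ contribute at most $C\tau\delta^\alpha\lesssim\delta^{1+a}$. Let $s\in[\tau,1-\tau]$, $t=s+\tau$ and $\zeta=X_s^j$. By \eqref{u2},
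\[
Y_s=e_{s-\tau}\nabla u_s(\zeta)+O(\delta^{a+\gamma}).
\]
Insert \eqref{u3} and multiply by $b_j(\zeta)$. The errors become $O(\delta^{3\kappa})$, and two terms are left.

The first is $\E[e_{s-\tau}\nabla\bar u_{s,t}(\zeta)\cdot b_j(\zeta)]$. By \eqref{ubar}, replacing $\bar u_{s,t}$ by $S_{j-3}\bar u_{s,t}$ has a negligible cost. The result is $\E G(X_{s-\tau}+B_{s-\tau,s})$, where
\[
G(y)=e_{s-\tau}\,\nabla S_{j-3}U_t(y+B_{s,t})\cdot b_j(y).
\]
This function is bounded by $C\delta^{\alpha-1}$ and satisfies the hypotheses of Lemma \ref{smooth} on $[s-\tau,s]$. So the first term is negligible.

The second is
\[
\int_0^\tau\E\big[e_{s-\tau}\nabla u_t(\zeta+B_{s,t})\cdot\nabla S_nb(\zeta+B_{s,s+r})\,b_j(\zeta)\big]dr .
\]
Let $\Theta$ correspond to $(P,P')=(S_n,\Delta_j)$. Increments of $\psi$ within $[s-\tau,t]$ are $O(\delta^{1+a})$. Therefore
\begin{align*}
e_{s-\tau}\nabla u_t(\zeta+B_{s,t})&=Y_t+O(\delta^{a+\gamma}),\\
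\nabla S_nb(\zeta+B_{s,s+r})\,b_j(\zeta)&=\Theta^r_{s+r}+O(\delta^{2\alpha-1+a}).
\end{align*}
As $\Theta^r_{s+r}$ is $\F_{s+r}$-measurable, \eqref{Y} lets us replace $Y_t$ by $Y_{s+r}$ as well. The second term thus equals
\[
\int_0^\tau\E[Y_{s+r}\cdot\Theta^r_{s+r}]\,dr+O(\delta^{\alpha+2a}).
\]
Fix $r$ and integrate in $s$. Lemma \ref{res}, both parts of Lemma \ref{sew} and \eqref{Y} show that this integral is $\la\delta^{2\alpha-1}\tau^\theta$ in absolute value. After integration in $r$ the bound is $\la\delta^{3\kappa}$. Summing over $j>n$ proves \eqref{rate}.

The quantity $\E U_0(x)$ does not depend on $X$. Letting $f(v,y)$ approximate $\phi(v)\cdot y$ for smooth $\phi$, we see that the characteristic functional of $X$ is determined. By \eqref{limiteq}, $B$ is a fixed measurable function of $X$ on $[0,1]$. So the joint law is determined too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
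Let $b^{(k)}\to b$ as in the definition of well-posedness. By Proposition \ref{apriori}, the laws of $(X^{(k)},B,W)$ are tight. In any limit $(X,B,W)$, the increments of $W$ after $s$ remain independent of the past of $X$ and $W$ up to $s$. Thus $X$ is adapted to a filtration of the required kind.

For fixed $n$, the functions $S_nb^{(k)}$ are uniformly bounded and converge locally uniformly to $S_nb$. So the bounds \eqref{ctrl} pass to the limit by Fatou's lemma. The same is true of
\[
\Big\|\sup_{t\le1}\Big|\psi^{(k)}_t-\int_0^tS_nb^{(k)}(X^{(k)}_s)ds\Big|\Big\|_m\lesssim2^{-\varepsilon n},
\]
which holds for some $\varepsilon>0$ by \eqref{N} and \eqref{ctrl}. The Borel--Cantelli lemma gives \eqref{limiteq}. Every limit is therefore a controlled solution, and Theorem \ref{compare} identifies its law.
\end{proof}

\section{Sharpness of the exponent}

It suffices to treat $d=1$ and $\alpha=\alpha_H$. In higher dimensions we use the same drift in the first coordinate. In this section $a=\alpha+1/H-1>0$. Both $\alpha+\frac1{2H}$ and $\alpha+2a$ are nonnegative. The first vanishes exactly when $H\le1/4$, and the second exactly when $H\ge1/4$.

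Fix an integer $\nu\ge3$. Let $\mathcal K=\{\pm1,\pm\nu,\pm(\nu+1)\}$ and
\[
b^{(j)}(y)=\delta^\alpha\sum_{k\in\mathcal K}e^{\mathrm iky/\delta},\qquad\delta=2^{-j}.
\]
These drifts are real, smooth and bounded in $\cC^\alpha$, and they tend to $0$ as distributions. Let $x+B+\psi^{(j)}$ be the corresponding solutions. For $p,q\neq0$ define
\[
I(p,q)=\int_0^\infty\!\!\int_0^\infty e^{-V_{p,q}(r,s)/2}\,dr\,ds,
\]
where
\[
V_{p,q}(r,s)=\operatorname{Var}(pB_{s,s+r}+qB_s)=p^2r^{2H}+q^2s^{2H}+pq\big[(r+s)^{2H}-r^{2H}-s^{2H}\big].
\]
The conditional variance of $B_{s,s+r}$ given $\F_s$ is $cr^{2H}$. So the correlation of adjacent increments stays away from $\pm1$, and
\begin{equation}\label{lnd}
V_{p,q}(r,s)\ge c\,(p^2r^{2H}+q^2s^{2H}).
\end{equation}
In particular $I(p,q)<\infty$. Put
\[
\mathfrak c=\sum_{\substack{k_1,k_2,k_3\in\mathcal K\\k_1+k_2+k_3=0}}k_1k_3\,I(k_1,-k_3),\qquad\mathfrak s^2=2\sum_{k\in\mathcal K}\int_0^\infty e^{-k^2r^{2H}/2}dr>0 .
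\]

\begin{proposition}\label{limit}
As $j\to\infty$, $\psi_1^{(j)}$ converges in law to a Gaussian variable with mean $\mathfrak c\,\mathbf 1_{\{H\ge1/4\}}$ and variance $\mathfrak s^2\,\mathbf 1_{\{H\le1/4\}}$.
\end{proposition}

\begin{proof}
We omit the superscript $(j)$.

\medskip\noindent{\it Step 1.} Define
\begin{gather*}
G_0(y)=b(x+B_t+y),\qquad G_1(y)=G_0'(y)\,b(x+B_{t-r}+y),\\
G_2(y)=G_1'(y)\,b(x+B_{t-r-s}+y).
\end{gather*}
For $t\ge3\tau$, three applications of the chain rule give
\begin{align*}
b(X_t)={}&G_0(\psi_{t-\tau})+\int_0^\tau G_1(\psi_{t-r-\tau})\,dr\\
&+\int_0^\tau\!\!\int_0^\tau G_2(\psi_{t-r-s-\tau})\,ds\,dr+O(\delta^{\alpha+3a}).
\end{align*}
Here $\tau^k\|G_k\|_\infty\la\delta^{\alpha+ka}$. The remainder tends to $0$, and so does the contribution of $t<3\tau$ to $\psi_1$. Write the trigonometric polynomial $G_k$ as $\bar G_k+G_k^\circ$, where $\bar G_k$ is its constant term.

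Apply Lemma \ref{smooth} to $G_0^\circ$, $G_1^\circ$ and $G_2^\circ$ on the intervals of length $\tau$ ending at $t$, $t-r$ and $t-r-s$. The corresponding terms have negligible conditional expectations given $\F_{t-3\tau}$. By Lemma \ref{sew}(i), their integrals in $t$ are $O(\delta^{\alpha+ka}\tau^\vartheta)$ for every $\vartheta<1/2$. These tend to $0$ for $k=1,2$, and also for $k=0$ when $H>1/4$.

We have $\bar G_0=0$. The terms $\bar G_1$ and $\bar G_2$ are functions of $B_{t-r,t}$ and $B_{t-r-s,t-r}$ alone, and differentiating them costs a factor $\delta^{-1}$. Each increment is the sum of its conditional mean given $\F_{t-h}$ and a part independent of $\F_{t-h}$. So \eqref{pred} gives
\begin{equation}\label{mix}
\tau^k\|\E_{t-h}\bar G_k-\E\bar G_k\|_m\la\delta^{\alpha+ka}\min(1,\tau/h)^{1-H}.
\end{equation}
By Lemma \ref{sew}(i), replacing $\bar G_k$ by its mean changes $\psi_1$ by $O(\delta^{\alpha+ka}\tau^\vartheta)$ for every $\vartheta<\min(1/2,1-H)$. This change tends to $0$, because $\alpha+a+\frac1{2H}\ge a$ and $\alpha+a+\frac{1-H}H=2a$.

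The term $\bar G_1$ is an odd function of $B_{t-r,t}$, so $\E\bar G_1=0$. Finally,
\[
\bar G_2=\delta^{3\alpha-2}\sum_{k_1+k_2+k_3=0}k_1k_3\exp\big\{\mathrm i(k_1B_{t-r,t}-k_3B_{t-r-s,t-r})/\delta\big\}.
\]
Since $\tau\delta^{-1/H}\to\infty$, scaling gives $\int_0^\tau\!\int_0^\tau\E\bar G_2\,ds\,dr=\delta^{\alpha+2a}(\mathfrak c+o(1))$. We have shown that, in probability,
\[
\psi_1-\int_0^1\Gamma_t\,dt\longrightarrow\mathfrak c\,\mathbf 1_{\{H\ge1/4\}},\qquad\Gamma_t=b(x+B_t+\psi_{t-\tau}),
\]
and that $\int_0^1\Gamma\to0$ when $H>1/4$.

\medskip\noindent{\it Step 2.} Let $H\le1/4$, so that $\delta^{2\alpha}\tau\la1$. Divide $[0,1]$ into equal intervals $[s_l,s_{l+1}]$ of length $\ell$ comparable to $\tau^{3/4}$. Put
\[
A_l=\int_{s_l}^{s_{l+1}}\Gamma_t\,dt,\qquad C_l=\E_{s_l}A_l .
\]
By Lemma \ref{smooth}, $|C_l|\lesssim\delta^\alpha\tau$, and $\E_{s_{l-1}}C_l$ is negligible for $l\ge1$. Hence $\sum C_l^2$ and $\E(\sum C_l)^2$ are both $\la\tau/\ell$, and tend to $0$. The martingale differences $A_l-C_l$ are bounded by $C\delta^\alpha\ell\to0$. By the martingale central limit theorem \cite[Corollary 3.1]{HH}, it remains to show that $\sum_l\E_{s_l}A_l^2\to\mathfrak s^2$ in probability. We have
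\[
\sum_l\E_{s_l}A_l^2=2\sum_l\int_{s_l}^{s_{l+1}}\!\!\int_0^{t-s_l}\E_{s_l}[\Gamma_t\Gamma_{t-r}]\,dr\,dt .
\]
The region $r>\tau$ is negligible, and the region $t<s_l+2\tau$ contributes $O(\tau/\ell)$. Elsewhere we replace $\psi_{t-\tau}$ by $\psi_{t-r-\tau}$ in $\Gamma_t$, at a total cost $O(\delta^a)$. The product is then a trigonometric polynomial in $\psi_{t-r-\tau}$. Its nonconstant part has negligible conditional expectation, by Lemma \ref{smooth}. Its constant term is $\delta^{2\alpha}\sum_{k\in\mathcal K}e^{\mathrm ikB_{t-r,t}/\delta}$. As in \eqref{mix}, this may be replaced by its mean at a total cost $O((\tau/\ell)^{1-H})$. Since $\delta^{2\alpha}=\delta^{-1/H}$, what is left converges to $\mathfrak s^2$.
\end{proof}

\begin{lemma}\label{ratchet}
If $H\ne1/2$, then $\mathfrak c\ne0$ for all large $\nu$.
\end{lemma}

\begin{proof}
The triples in the definition of $\mathfrak c$ are the permutations of $\pm(1,\nu,-\nu-1)$. The function $I$ is symmetric, even and homogeneous of degree $-2/H$. With $\varepsilon=1/\nu$ and $p=1+\varepsilon$, it follows that
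\begin{equation}\label{c}
\frac{\mathfrak c}{4\nu^{2-2/H}}=\varepsilon\big[I(1,-\varepsilon)-I(p,\varepsilon)\big]-\varepsilon^2I(p,\varepsilon)-p\,I(1,p).
\end{equation}
In $I(1,-\varepsilon)$ and $I(p,\varepsilon)$, replace $s$ by $\varepsilon^{-1/H}s$. The two variances become
\[
pr^{2H}+s^{2H}-\varepsilon^{1/H-1}D_\varepsilon\qquad\text{and}\qquad pr^{2H}+s^{2H}+p\,\varepsilon^{1/H-1}D_\varepsilon,
\]
where
\[
D_\varepsilon=\varepsilon^{-1/H}\big[(s+\varepsilon^{1/H}r)^{2H}-s^{2H}\big]\longrightarrow2Hrs^{2H-1}.
\]
By \eqref{lnd}, both variances are at least $c(r^{2H}+s^{2H})$. Moreover $0\le D_\varepsilon\le2Hr\,(s^{2H-1}+(r+s)^{2H-1})$. By the mean value theorem and dominated convergence, the first term in \eqref{c} tends to
\[
\int_0^\infty\!\!\int_0^\infty2Hrs^{2H-1}e^{-(r^{2H}+s^{2H})/2}\,dr\,ds=2\int_0^\infty re^{-r^{2H}/2}dr=2I(1,1).
\]
Likewise $\varepsilon^{1/H}I(p,\varepsilon)\to I_0:=(\int_0^\infty e^{-r^{2H}/2}dr)^2$ and $pI(1,p)\to I(1,1)$. So \eqref{c} equals
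\[
I(1,1)+o(1)-\varepsilon^{2-1/H}(I_0+o(1)).
\]
This tends to $I(1,1)>0$ if $H>1/2$, and to $-\infty$ if $H<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
If the equation were well posed, comparison with the constant sequence of zero drifts would give $\psi^{(j)}_1\to0$ in law. For large $\nu$ this contradicts Proposition \ref{limit} and Lemma \ref{ratchet}.
\end{proof}

\begin{remark}
For $H=1/2$ we have $I(p,q)=4/(pq)^2$, and \eqref{c} vanishes identically. This agrees with the absence of a mean current for Brownian motion in a periodic potential.
\end{remark}

\section{Existence and regularity of local time}

The solutions constructed above differ from $B$ by an adapted process that is H\"older continuous of some order greater than $H$. Hence Theorem \ref{main}(3) is a consequence of the following statement.

\begin{theorem}
Let $dH<1$ and $X=x+B+\psi$, where $\psi$ is adapted and almost surely $\beta$-H\"older continuous for some $\beta>H$. Then $X$ has a local time with all the properties listed in Theorem \ref{main}(3).
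\end{theorem}

\begin{proof}
After decreasing $\beta$ slightly and stopping $\psi$, we may assume that $|\psi_{s,t}|\le C(t-s)^\beta$ with a deterministic $C$. Fix $p\in(dH,1)$. Let $k_j$ be the kernel of $\Delta_j$.

\medskip\noindent{\it Step 1.} Let $\pi$ be the conditional law of $X_t$ given $\F_s$. We show that $\pi$ has a bounded density and that, for some $\varepsilon>0$,
\begin{equation}\label{dens}
\|\pi\|_\infty\lesssim(t-s)^{-p},\qquad\|\Delta_j\pi\|_\infty\lesssim2^{-\varepsilon j}(t-s)^{-p}.
\end{equation}
Let $j_0\ge1$ be the least index with $\tau_{j_0}\le t-s$, and put $w_j(y)=2^{jd}(1+2^j|y|)^{-d-1}$. For $j\ge j_0$, Lemma \ref{smooth} shows that $\E_sk_j(y-X^j_t)$ is negligible. Since $2^j\tau^\beta\lesssim2^{-\varepsilon j}$, we also have
\[
|k_j(y-X_t)-k_j(y-X_t^j)|\lesssim2^{-\varepsilon j}w_j(y-X_t).
\]
Take a probability density $\phi$ with spectrum in the unit ball, and let $\phi_j=2^{jd}\phi(2^j\cdot)$. Then $w_j\lesssim w_j*\phi_{j-1}$ and $\phi_{j-1}*\pi=\phi_{j-1}*S_{j-1}\pi$. Therefore $w_j*\pi\lesssim\|S_{j-1}\pi\|_\infty$, and
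\[
\|\Delta_j\pi\|_\infty\lesssim2^{-\varepsilon j}\big(1+\|S_{j-1}\pi\|_\infty\big),\qquad j\ge j_0 .
\]
For $j<j_0$ we use the trivial bound $C2^{jd}$. Iteration gives $\sup_j\|S_j\pi\|_\infty\lesssim2^{j_0d}$. Now \eqref{dens} follows, because $2^{j_0(d+\varepsilon)}\lesssim(t-s)^{-p}$ for small $\varepsilon$.

\medskip\noindent{\it Step 2.} Let $L^j_t(y)=\int_0^tk_j(y-X_v)dv$. By \eqref{dens},
\begin{align*}
\E_s|L^j_{s,t}(y)|^2&\le2\int_s^t\!\!\int_v^t\E_s\big[|k_j(y-X_v)|\,|\E_vk_j(y-X_r)|\big]\,dr\,dv\\
&\lesssim2^{-\varepsilon j}(t-s)^{2-2p}.
\end{align*}
We use the John--Nirenberg inequality in the following form \cite{Le2}. If a continuous adapted process $A$ satisfies $\E_r|A_{r,v}|\le c$ almost surely for all $s\le r\le v\le t$, then $\|A_{s,t}\|_m\le C_mc$. Together with \eqref{sob}, it yields
\[
\tn{L^j_{s,t}}_m\lesssim2^{j(d/m-\varepsilon/2)}(t-s)^{1-p}.
\]
Take $m$ large and apply Kolmogorov's criterion with values in $C(D)$, where $D$ is a closed ball. Almost surely, $\sum_jL^j$ converges in $C^q([0,1];C(D))$ for every $q<1-p$. Its partial sums are the functions obtained by applying $S_n$ to the occupation measure. Hence the limit $L$ is a jointly continuous occupation density. It vanishes outside the compact range of $X$, so the H\"older bound is uniform in $y\in\R^d$. Letting $p\downarrow dH$ gives the stated regularity and $\mathfrak h(t)\ge1-dH$.

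\medskip\noindent{\it Step 3.} The reverse inequality follows from the occupation formula, as in \cite{LO}. For $H'<H$, the path of $X$ on $[t,t+h]$ stays in a ball of radius $C(\omega)h^{H'}$. Thus, for all $t<1$ and small $h$,
\[
h=\int\big(L(t+h,y)-L(t,y)\big)dy\le C(\omega)\,h^{dH'}\sup_y\big(L(t+h,y)-L(t,y)\big).
\]
So $\mathfrak h(t)\le1-dH'$, and we let $H'\uparrow H$.
\end{proof}

\end{document}
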